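\documentclass[english]{smfart}
\usepackage[english]{babel}
\usepackage{smfthm}
\usepackage{euscript}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\scr}[1]{\EuScript{#1}}
\newcommand{\OO}{{\scr{O}}}
\newcommand{\LA}{{\mathrm{LA}}}
\newcommand{\Ind}{\mathop{\mathrm{Ind}}\nolimits}
\newcommand{\Fil}{{\mathrm{Fil}}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\cris}{{\mathrm{cris}}}
\newcommand{\pst}{{\mathrm{pst}}}
\newcommand{\ad}{\mathop{\mathrm{ad}}\nolimits^0}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\be}{{\mathbf{e}}}
\newcommand{\bd}{{\mathbf{d}}}
\newcommand{\bb}{{\mathbf{b}}}
\newcommand{\bz}{{\mathbf{z}}}
\newcommand{\ip}[1]{\langle #1 \rangle}

\title[interpolation at infinite slope]{$p$-adic interpolation of
  critical $L$-values of modular forms of infinite slope}
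\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle
\tableofcontents

\section{Introduction}

The $p$-adic $L$-function of a newform $f$, as constructed by
Mazur--Swinnerton-Dyer, Amice--V\'elu and Vishik (see \cite{mtt}),
depends on the choice of a nonzero eigenvalue of $U_p$.  The same
eigenvalue places $f$ on the eigencurve \cite{colmaz}, along which
these $L$-functions fit together into a function of two variables
(\cite{kitagawa}, \cite{gs}, \cite{panchishkin}, \cite{emerton},
\cite{bellaiche}).  Ramsey \cite{ramsey}, extending work of Hida, has
interpolated square roots of ratios of twisted central values on the
same curve.  All of this requires finite slope.  Once twisting by
Dirichlet characters is allowed, the forms left out are exactly those
that are supercuspidal at $p$.  They include the form of every
elliptic curve that does not become semistable over an abelian
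extension of $\Q_p$.

Much less is known for such forms.  Kato's zeta element \cite{kato} is
available, and Nakamura \cite{nakamura} and Colmez--Wang \cite{cw}
have extended it over universal deformation rings.  But it is a
cohomology class, and the usual way of extracting a function from it
requires a triangulation; this gap is pointed out in the introduction
of \cite{nakamura}.  Rodrigues Jacinto \cite{rj} obtains a function on
a region of highly ramified characters, which does not contain the
trivial one.  The sign decomposition of \cite{bkno} concerns self-dual
representations, and so does not allow the cyclotomic variable to
move.  For forms with complex multiplication there are the
constructions of Andreatta--Iovita \cite{ai} and Kriz \cite{kriz}.  As
for families, Conti \cite{conti} proves under a residual hypothesis
that a family of supercuspidal forms along which a nonzero Frobenius
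eigenvalue is interpolated has complex multiplication.

In this paper we construct a two-variable $p$-adic $L$-function
through a supercuspidal form without complex multiplication.  As a
consequence we attach to the form itself a $p$-adic $L$-function near
the central point, whose order of vanishing there bounds the Selmer
rank.  Two features of the finite-slope theory are given up.  No
Frobenius eigenvalue is interpolated.  Moreover, for forms of depth
zero (the case of elliptic curves) small denominators appear, and the
functions we obtain are infinitely differentiable on a Diophantine set
rather than analytic.

Let $p\geq 5$ be a prime, let $G$ be the absolute Galois group of
$\Q_p$, and let $\varepsilon$ be the cyclotomic character.  We fix an
isomorphism $\C\cong\C_p$ and suppress it from the notation.  If
$f=\sum a_nq^n$ is a newform of level $N$, we write $\rho_f$ for the
$p$-adic representation in which geometric Frobenius at $\ell\nmid Np$
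has trace $a_\ell$.  We will assume the hypotheses of \cite{nakamura}:
\begin{itemize}
\item[(H)] $\overline{\rho}_f$ is absolutely irreducible over
  $\Q(\zeta_p)$, and $\overline{\rho}_f|_G$ has only scalar
  endomorphisms and is not an extension of two characters whose ratio
  is $1$ or $\overline{\varepsilon}^{\pm1}$.
\end{itemize}
The conditions at $p$ hold whenever $\overline{\rho}_f|_G$ is
absolutely irreducible.

Suppose that $f$ has weight $k_0$ and is supercuspidal at $p$.  For a
primitive Dirichlet character $\theta$, put
$L^{(N)}(f,\theta,s)=\sum_{(n,N)=1}a_n\theta(n)n^{-s}$, and let
$n_\theta\geq 2$ be the exponent of $p$ in the level of
$f\otimes\theta$.  We say that $f$ has \emph{depth zero} if
$n_\theta=2$ for some $\theta$.  The role of the usual Euler-like
factor is played by
$$\scr{E}_\theta(k,j)=\begin{cases} p^{\,n_\theta j/2} & n_\theta\geq
3\\ p^{\,pj/(p-1)}/(\alpha)_j & n_\theta=2,\end{cases}$$ where
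$(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$ and
\begin{equation}\label{alpha}
\alpha=\frac{\nu_\theta-p(k-k_0)}{p^2-1}+\left\lfloor
\frac{j}{p-1}\right\rfloor .
\end{equation}
Here $\nu_\theta$ is an integer, not divisible by $p^2-1$, that
records the inertial type of $f\otimes\theta$ (see Section
\ref{sec:interp}).

For $0<\delta\leq 1$, call $\xi\in\Z_p$ \emph{$\delta$-Diophantine} if
$|\xi-l|_p\geq\delta(1+|l|_\infty)^{-2}$ for all $l\in\Z$.  A pair
$(k,j)$ is \emph{$\delta$-regular} for $\theta$ if $n_\theta\geq 3$,
or if $n_\theta=2$ and both $\alpha$ and $\alpha+j$ are
$\delta$-Diophantine.  A function on $\Z_p^d$ is \emph{smooth} if it
is a sum $\sum_nF_n$ in which $F_n$ is analytic on every ball of
radius $p^{-n}$, with Gauss norm $O(p^{-Cn})$ for every $C$.  Such a
function has an asymptotic Taylor expansion at each point.  Finally,
$M_0$ denotes a certain multiple of $2(p^2-1)$ that is prime to $p$
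and depends only on $p$ (see Lemma \ref{periods}).

Our main result is as follows.
\begin{theo}\label{maintheorem}
  Let $f$ be a newform of weight $k_0\geq 2$ and level $N$, without
  complex multiplication, that is supercuspidal at $p$ and satisfies
  (H).  There exist a positive multiple $M$ of $2M_0$ and a set
  $\scr{K}\subseteq k_0+M\Z_{\geq 0}$ containing $k_0$ and all
  $k_0+Mp^n$, and for each $k\in\scr{K}$ there exist a newform $f_k$
  of weight $k$ and level $N$, supercuspidal at $p$, and periods
  $\Omega_k^\pm\in\C^\times$, such that $f_{k_0}=f$ and the following
  hold.
  \begin{enumerate}
  \item[(a)] For each $\ell\nmid N$, the map $k\mapsto a_\ell(f_k)$ is
    the restriction of a smooth function.
  \item[(b)] Fix $\theta$, a residue class $j_0$ modulo $M_0$, and
    $\delta$.  There is a smooth function on $\Z_p^2$ that takes the
    value
    $$\scr{L}(k,\theta,j)=\scr{E}_\theta(k,j)\,(j-1)!\,
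    \frac{L^{(N)}(f_k,\theta,j)}{(2\pi i)^j\,\Omega_k^\pm},\qquad
    \pm=(-1)^j\theta(-1),$$ at every $\delta$-regular pair $(k,j)$
    with $k\in\scr{K}$, $j\equiv j_0$ and $1\leq j\leq k-1$.
  \item[(c)] If $f$ does not have depth zero, then $\scr{K}$ is all of
    $k_0+M\Z_{\geq0}$ and these functions may be taken to be locally
    analytic.
  \end{enumerate}
\end{theo}

Formula (\ref{alpha}) extends by continuity to $j=s\in
\Z/M_0\Z\times\Z_p$.  Call $s$ \emph{regular} if $(k_0,s)$ is
$\delta$-regular for some $\delta$.  Every integer is regular, and so
is almost every $s$ for Haar measure.

\begin{coro}\label{onevariable}
  Let $s$ be regular, put $k_n=k_0+Mp^n$, and let $j_n$ be the least
  positive integer congruent to $s$ modulo $M_0p^n$.  Then the limit
  $$L_p(f,\theta,s)=\lim_{n\to\infty}\scr{L}(k_n,\theta,j_n)$$ exists,
  and it has the following properties.
  \begin{enumerate}
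  \item[(a)] It equals $\scr{L}(k_0,\theta,s)$ for $s=1,\dots,k_0-1$.
    On the $\delta$-regular $s$ of a given class modulo $M_0$ it is
    the restriction of a smooth function, and it has a well-defined
    Taylor series at every integer.
  \item[(b)] If $k_0$ is even, then
    $$\dim H^1_f(\Q,\rho_f\otimes\theta\varepsilon^{k_0/2})\leq
    \mathop{\mathrm{ord}}_{s=k_0/2}L_p(f,\theta,s).$$
  \item[(c)] If $\rho_f|_G$ is not induced from a character, the
    construction can be made in two ways.  For all but finitely many
    positive integers $s$, at least one of the two resulting values
    $L_p(f,\theta,s)$ is nonzero.
  \end{enumerate}
\end{coro}

On the central line we get a local analog of the theorem of
\cite{ramsey}.
\begin{coro}\label{squareroots}
  Suppose also that $f$ has trivial nebentypus.  Let $D$ and $D'$ be
  fundamental discriminants of the same sign with $D/D'\in
  (\Q_\ell^\times)^2$ for all $\ell\mid N$, and suppose that neither
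  $f\otimes\chi_D$ nor $f\otimes\chi_{D'}$ has vanishing central
  value.  For small $\delta$, there is a smooth function $\Phi$ on a
  neighborhood of $k_0$ such that
  $$\Phi(k)^2=\frac{L(f_k\otimes\chi_D,k/2)}
  {L(f_k\otimes\chi_{D'},k/2)}$$ for all $k\in\scr{K}$ in this
  neighborhood with $(k,k/2)$ $\delta$-regular.
\end{coro}

\begin{rema}\
  \begin{enumerate}
  \item The periods do not depend on $\theta$ or $j$.  Thus Theorem
    \ref{maintheorem} gives Kummer congruences between ratios of
    critical values, in which no periods appear.
  \item If $f$ belongs to an elliptic curve $\scr{A}$, then Corollary
    \ref{onevariable} provides a $p$-adic $L$-function near $s=1$ at
    an additive, potentially supersingular prime, together with the
    inequality $\mathrm{rank}\,\scr{A}(\Q)\leq
    \mathrm{ord}_{s=1}L_p(f,1,s)$ of a $p$-adic Birch and
    Swinnerton-Dyer conjecture.
  \item The Frobenius eigenvalues of $f_k$ at $p$ have valuation
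    $(k-1)/2$, so there is no conflict with \cite{conti}.
  \item We prove no formula for the leading term of $L_p$.  Unlike the
    theorem of \cite{ramsey}, Corollary \ref{squareroots} says nothing
    at weights where a central value vanishes.
  \end{enumerate}
\end{rema}

The Weil--Deligne representation of $f$ at $p$ is induced from a
quadratic field $L$.  The proof rests on a single computation with the
two Lubin--Tate periods $t_1$ and $t_2$ of $L$.  For a Gauss sum $c$,
consider the polar part of $ct_1^{-a}t_2^{-b}$ at the distinguished
point of the Fargues--Fontaine curve.  Its order is $a$, so it cannot
vary continuously with $a\in\Z_p$ in $B_\dR/B_\dR^+$.  In Section
\ref{sec:polar} we show that, after multiplication by an explicit
constant, it does vary continuously on the \emph{boundary} of a
suitable neighborhood of that point.  There it is an incomplete gamma
function if $c$ is wildly ramified, and an incomplete beta function if
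$c$ is tame.

We use these polar parts twice.  In Section \ref{sec:local} they serve
as gluing data for a family of representations of $G$, which is made
global in Section \ref{sec:global} using theorems of Newton--Thorne
and the Fontaine--Mazur conjecture.  In Section \ref{sec:interp} they
produce cohomology classes that interpolate Bloch--Kato exponentials
along this family.  Following the method of Perrin-Riou \cite{pr}, we
then pair these classes with the zeta elements of Kato and Nakamura.

\section{Smooth functions and small denominators}\label{sec:smooth}

Throughout, $E$ is a finite extension of $\Q_p$ that we enlarge when
necessary.  Let $\LA_n$ be the algebra of $E$-valued functions on
$\Z_p^d$ that are analytic on all balls of radius $p^{-n}$, with its
Gauss norm $\|\cdot\|_n$.  For $Z\subseteq\Z_p^d$, let $\scr{C}(Z)$
consist of the functions on $Z$ that can be written as $\sum_nF_n|_Z$
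with $F_n\in\LA_n$ and $p^{n^2}\|F_n\|_n\to0$.  We give it the
infimum, over all such expressions, of $\max_np^{n^2}\|F_n\|_n$.  This
makes $\scr{C}(Z)$ a Banach algebra whose elements are restrictions of
smooth functions.  Pull-back by an affine map with coefficients in
$\Z_p$ does not increase these norms.

By a \emph{parameter algebra} we mean either some $\scr{C}(Z)$ or, in
what we call the \emph{analytic case}, some $\LA_n$ together with a
dense subset $Z$ of $\Z_p^d$.  If $A$ is a parameter algebra and $W$
is a Banach space, then $W\ho A$ is a space of $W$-valued functions on
$Z$, as one sees by choosing an orthonormal basis for an equivalent
norm on $W$.  Identities in $W\ho A$ may therefore be checked at the
points of $Z$.

Suppose that $d=1$ and $0\in Z$.  To \emph{shrink} $A$ is to make a
substitution $x\mapsto p^rx$ and to replace $Z$ by its preimage.  By
examining each $F_n$ we find that
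\begin{equation}\label{shrink}
  \|F(p^rx)-F(0)\|=O(p^{-r})\|F\|\qquad (F\in W\ho A).
\end{equation}

Almost every element of $\Z_p$ is $\delta$-Diophantine for some
$\delta$, since $\sum l^{-2}$ converges.  So is every element of
$(p^2-1)^{-1}\Z\smallsetminus\Z$, since a nonzero integer $n$
satisfies $|n|_p\geq|n|_\infty^{-1}$.

\begin{lemm}\label{dioph}
  Let $\xi$ be $\delta$-Diophantine.  Let
  $\xi_n\in(p^2-1)^{-1}\Z\smallsetminus\Z$ satisfy $\xi_n\equiv\xi$
  modulo $p^n$ and $|\xi_n|_\infty\leq Cp^n$.  Then the $\xi_n$ are
  $\delta'$-Diophantine for some $\delta'$ depending only on $p$,
  $\delta$ and $C$.
\end{lemm}
\begin{proof}
  If $\delta(1+|l|_\infty)^{-2}>p^{-n}$, then $|\xi_n-l|_p=|\xi-l|_p$.
  Otherwise $p^n\leq\delta^{-1}(1+|l|_\infty)^2$, and we use
  $|\xi_n-l|_p^{-1}\leq(p^2-1)(Cp^n+|l|_\infty)$.
\end{proof}

\begin{lemm}\label{series}
  Let $(w_i)_{i\geq0}$ be a sequence in a Banach space $W$ with
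  $\|w_i\|=O(r^i)$.
  \begin{enumerate}
  \item[(a)] If $r<p^{1/(p-1)}$, then $\sum_i(a-1)\cdots(a-i)w_i$ is a
    locally analytic function of $a\in\Z_p$.
  \item[(b)] If $r<1$, then $\sum_i(\gamma)_iw_i/(\alpha)_{i+1}$ lies
    in $W\ho\scr{C}(Z)$, where $Z$ is the set of
    $(\alpha,\gamma)\in\Z_p^2$ with $\alpha$ $\delta$-Diophantine.
  \end{enumerate}
\end{lemm}
\begin{proof}
  By a theorem of Amice, $\lfloor i/p^n\rfloor!\binom{x}{i}$ has norm
  $1$ in $\LA_n$.  Taking $n$ large gives (a).  For (b), write
  $$\frac{(\gamma)_i}{(\alpha)_{i+1}}=\binom{\gamma+i-1}{i}
  \sum_{l=0}^i\binom{i}{l}\frac{(-1)^l}{\alpha+l}.$$ Put
  $H=\delta^{-1}(1+i)^2$ and let $n$ be minimal with $p^n>H$.
  Replacing $1/(\alpha+l)$ by $0$ wherever its absolute value exceeds
  $H$ changes nothing on $Z$, and turns the right side into an element
  of $\LA_n$ of norm at most $H$.  Since $n=O(\log i)$, we have
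  $p^{n^2}Hr^i\to0$.
\end{proof}

\section{Periods on the Fargues--Fontaine curve}\label{sec:curve}

Let $L\subseteq E$ be a quadratic extension of $\Q_p$, with
ramification index $e$ and residue field $\F_q$.  Take the uniformizer
$\pi=p$ if $e=1$, and one with $\pi^2\in p\mu_{p-1}$ if $e=2$.
Consider the Lubin--Tate group with $[\pi](T)=\pi T+T^q$.  We write
$\oplus$ for its addition, $(\pi_n)$ for a compatible system of
primitive $\pi^n$-torsion points, and $\beta_1:G_L\to\OO_L^\times$ for
its character.  Put $\beta_2=\varepsilon\beta_1^{-1}$ and fix $\tau\in
G\smallsetminus G_L$.  By local class field theory, the conjugate
$\beta_1^\tau$ differs from $\beta_2$ by a character of order dividing
$p-1$.  We write $\Ind$ for induction from $G_L$ to $G$.

Our references for the following facts are \cite{ff}, \cite{kl} and
\cite[\S9]{colmez}.  Let $\mathbf{A}$ be the ring of $\OO_L$-Witt
vectors of $\OO_{\C_p^\flat}$, let $Y$ be the associated adic space,
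and let $X=Y/\varphi_q^\Z$.  The curve $X$ is the base change to $L$
of the Fargues--Fontaine curve of $\Q_p$, so it carries an $L$-linear
action of $G$.  Above the distinguished point lie a point $\infty$,
given by the canonical $\OO_L$-linear map $\mathbf{A}\to\OO_{\C_p}$,
and its translate $\tau\infty$.  We have $H^0(X,\OO)=L$ and
$H^1(X,\OO)=0$.

There are elements $T_n$ in the maximal ideal of $\mathbf{A}$, for
$n\geq0$, with value $\pi_n$ at $\infty$ (where $\pi_0=0$), such that
$$\varphi_q(T_n)=[\pi](T_n),\qquad [\pi](T_{n+1})=T_n,\qquad \sigma
T_n=[\beta_1(\sigma)](T_n)\quad(\sigma\in G_L).$$ The ideal of
$\infty$ in $\mathbf{A}$ is generated by $Q=T_0/T_1=T_1^{q-1}+\pi$.
Let $t_1$ be the Lubin--Tate logarithm of $T_0$, let
$t=\log[\underline{\zeta}]$ be Fontaine's period, and put $t_2=t/t_1$.
Then $G_L$ acts on $t_i$ through $\beta_i$.  If $e=1$, we also put
$$u=-T_1^{q-1}/p,\qquad y=Q/p=1-u.$$

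We use two kinds of neighborhood $U$ of $\infty$ in $Y$, with radii in
$p^\Q$.
\begin{itemize}
\item A \emph{disc} is a set $\{|Q|\leq\varrho\}$ with
  $\varrho<|\pi|$.  Its boundary is $\partial U=\{|Q|=\varrho\}$.
\item If $e=1$, the \emph{annulus} is $\{r_0\leq|u|\leq r_0^{-1}\}$,
  for a fixed $r_0<1$ close to $1$.  Its boundary $\partial U$ is the
  union of the two circles $|u|=r_0^{\pm1}$.  It contains all the
  discs.
\end{itemize}
In either case $U$ is a $G_L$-stable affinoid that embeds in $X$, and
$t/Q$ is a unit on $U$.  Moreover $U$ is disjoint from $\tau U$.
Indeed, if $e=1$ they lie at different radii.  If $e=2$, the ideals of
$\infty$ and $\tau\infty$ are generated by $\pi\mp[\pi^\flat]$, and
these two elements have sum $2\pi$.

Let $U^c$ be the quasi-compact open in $X$ obtained by removing
$U\smallsetminus\partial U$ and its translate by $\tau$.  Consider the
Banach algebras
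$$R=\OO(U^c)\otimes_LE,\qquad S=\OO(U)\otimes_LE,\qquad
S^\partial=\OO(\partial U)\otimes_LE.$$ Put $B^+=B_\dR^+\otimes_LE$
and $B=B^+[1/t]$.  Then $B^+$ is the $Q$-adic completion of $S$, and
$S[1/Q]/S=B/B^+$.  The Mayer--Vietoris sequence of $X$ reads
\begin{equation}\label{mv}
0\longrightarrow E\longrightarrow R\oplus\Ind S\longrightarrow\Ind
S^\partial\longrightarrow0.
\end{equation}
It follows, using the open mapping theorem, that $S\to S^\partial$ is
injective with closed image.  Hence
\begin{equation}\label{fund}
0\longrightarrow E\longrightarrow R\longrightarrow\Ind(S^\partial/S)
\longrightarrow0
\end{equation}
is an exact sequence of Banach representations of $G$.  It contains
the fundamental exact sequence $0\to E\to B_e\otimes_{\Q_p}E\to
\Ind(B/B^+)\to0$ of $p$-adic Hodge theory, where
$B_e=B_\cris^{\varphi=1}$.  Both (\ref{mv}) and (\ref{fund}) split as
sequences of Banach spaces.

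We write $F\sim F'$ if $F=F'(1+F'')$ with $F''$ topologically
nilpotent in $S$.

\begin{lemm}\label{periods}
  There is a multiple $M_0$ of $2(p^2-1)$, prime to $p$ and depending
  only on $p$, such that the following hold.
  \begin{enumerate}
  \item[(a)] On a disc, $(t_1/Q)^{M_0}\sim p^{M_0/(e(q-1))}$ and
    $t_2^{M_0}\sim p^{\eta_0M_0}$, where
    $$\eta_0=\frac1{p-1}+1-\frac1e-\frac1{e(q-1)}.$$
  \item[(b)] On the annulus, $t_1\sim pyT_1$ and $t_2^{M_0}\sim
    T_1^{pM_0}$.
  \end{enumerate}
\end{lemm}
\begin{proof}
  In both cases $|T_0|<|\pi_1|$, so $t_1\sim T_0=QT_1$.  On a disc we
  have $T_1^{q-1}\sim-\pi$.  This gives both claims about $t_1$.

  Put $\mu=[\underline{\zeta}^{1/p}]-1$ and
  $\xi=((1+\mu)^p-1)/\mu$.  Up to a unit of $\mathbf{A}$, the element
  $\xi$ is $Q$ if $e=1$ and $Q(\pi+[\pi^\flat])$ if $e=2$.  Every unit
  of $\mathbf{A}$ is $\sim$ a root of unity of order prime to $p$.  So
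  on a disc, $\xi\sim\zeta\pi^{e-1}Q$ for such a root of unity
  $\zeta$.  In particular $|\xi|<|p|$, whence $\mu^{p-1}\sim-p$ and
  $t=\log(1+\mu\xi)\sim\mu\xi$.  This proves (a), as there are only
  three fields $L$ to consider.

  On the annulus we have $|T_1^p|>|p|$, so the congruence
  $\varphi(T_1)\equiv T_1^p$ modulo $p$ gives $\varphi(T_1)\sim
  T_1^p$.  Thus $\varphi(Q)\sim p$ and $\varphi(t_1)\sim pT_1^p$.
  Since $\varphi^2(t_1)=pt_1$, the product $t_1\varphi(t_1)$ is an
  eigenvector of $\varphi$ with eigenvalue $p$.  It vanishes at
  $\infty$, so it lies in $\Q_p^\times t$.  Hence $t_2\sim vT_1^p$
  with $v\in\Q_p^\times$.  Comparison with (a) at $\infty$ shows that
  $v$ is a unit, because $\eta_0=p/(q-1)$ when $e=1$.
\end{proof}

From now on we assume that $E$ contains $p^{1/M_0}$.  Note that if
$v^{M_0}\sim1$, then $a\mapsto v^a$, restricted to a class of integers
modulo $M_0$, extends to a locally analytic map $\Z_p\to S$.

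\section{Interpolation of polar parts}\label{sec:polar}

Let $\psi$ be a nontrivial character of $\OO_L^\times$ of finite order
and conductor $\pi^n$, regarded as a character of $G_L$ via $\beta_1$.
We call $\psi$ \emph{wild} if $n\geq2$ and \emph{tame} if $n=1$, and
in the tame case we assume that $e=1$.  Choose a unit $c_\psi$ of
$\overline{\Q}_p\otimes_LE\subseteq B^+$ on which $G_L$ acts through
$\psi$.  It is unique up to $E^\times$.

Fix $R_0>1$ in $p^\Q$ with $R_0^q<|\pi|^{-1}$,
$R_0|\pi_1|<|\pi_2|$ and $R_0<p^{(p-1)/(pq)}$.  Let $U_\psi$ be the
disc of radius $|\pi|^nR_0^q$ if $\psi$ is wild, and the annulus if
$\psi$ is tame.  Thus $U_\psi$ gets smaller as the conductor grows.
In this section $S$ and $S^\partial$ are formed from $U_\psi$.

Let $(a,b)$ run through the pairs of integers with $a\geq1$ in a fixed
class $(a_0,b_0)$ modulo $M_0$.  If $\psi$ is tame, it is the $\nu$th
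power of the Teichm\"uller character for some $\nu$ not divisible by
$q-1$.  In that case we fix any $\alpha_0\in\nu/(q-1)+\Z$ and put
$$\alpha=\alpha_0+\frac{(a-a_0)+p(b-b_0)}{q-1}.$$ This is never an
integer.  Define
$$\Gamma_\psi(a,b)=p^{\eta_0(b-a)}(a-1)!\cdot\begin{cases}
p^{(n+e-1)a/e}&\psi\text{ wild}\\ p^{pa/(p-1)}/(\alpha)_a&\psi\text{
  tame}\end{cases}$$ and
$$P_\psi(a,b)=\Gamma_\psi(a,b)\,c_\psi t_1^{-a}t_2^{-b}\in
B/B^+\subseteq S^\partial/S.$$ The group $G_L$ acts on $P_\psi(a,b)$
through $\psi\beta_1^{-a}\beta_2^{-b}$.

\begin{prop}\label{wild}
  If $\psi$ is wild, then $P_\psi$ extends to a locally analytic map
  $\Z_p^2\to S^\partial/S$.
\end{prop}
\begin{proof}
  Enlarge $E$ to contain $\pi_n$ and an element $\varpi$ with
  $\varpi^{p-1}=-p$.  We first construct $w,z\in S$ such that
  \begin{equation}\label{wz}
    w=c_\psi\exp(z)\ \text{ in }B^+,\qquad
    z\sim\zeta\varpi\pi^{-n}Q\ \text{ for some }\zeta\in\mu_{q-1}.
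  \end{equation}
  We have $Q=Q_n(T_n)$, where $Q_n=[\pi^n]/[\pi^{n-1}]$ is the monic
  polynomial whose roots are the primitive $\pi^n$-torsion points.
  Around such a point $\pi'=[g](\pi_n)$, consider the set of
  $T=\pi'\oplus\pi_1x$ with $|x|\leq R_0$.  There we have
  $$[\pi](T)=[\pi](\pi')\oplus\pi\pi_1(x-x^q).$$ Writing a tilde for
  Teichm\"uller representatives, we deduce that $[\pi^n](T)\sim
  \pi^n\pi_1(x-x^q)$ and $[\pi^{n-1}](T)\sim\tilde g\pi_1$, so that
  $$Q_n(T)\sim\tilde g^{-1}\pi^n(x-x^q).$$ Now $|Q_n(T)|$ is a
  strictly increasing function of the distance from $T$ to the nearest
  root.  Hence the affinoid $\{|Q_n|\leq|\pi|^nR_0^q\}$ is the
  disjoint union of these sets, one for each $g$ modulo $\pi^{n-1}$.
  Functions on it pull back to $S$ via $T_n$, and their expansions at
  the roots of $Q_n$ determine their images in $B^+$.  In particular,
  we may take $c_\psi$ to come from the function that equals $\psi(g)$
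  near $[g](\pi_n)$.

  Dwork's series $\Theta(x)=\exp(\varpi(x-x^q))$ converges for
  $|x|\leq R_0$, and $v\mapsto\Theta(\tilde v)$ is a nontrivial
  additive character of $\F_q$ (see \cite[Ch.~14]{lang}).  So there is
  a $\zeta\in\mu_{q-1}$ with $\psi(1+\pi^{n-1}v)=\Theta(\zeta\tilde
  v)$ for all $v$.  The roots of $Q_n$ in the set around $\pi'$ are
  the points $[g(1+\pi^{n-1}v)](\pi_n)$, and they have coordinate
  $x=\tilde g\tilde v$.  On this set define
  $$w=\psi(g)\Theta(\zeta\tilde g^{-1}x),\qquad z=\varpi\zeta\tilde
  g^{-1}(x-x^q).$$ At each root, the expansions of $w$ and
  $c_\psi\exp(z)$ have the same value and the same logarithmic
  derivative $dz$.  This proves (\ref{wz}).

  Expanding $c_\psi=w\exp(-z)$ gives
  $$(-1)^{a-1}(a-1)!\,c_\psi z^{-a}\equiv
  w\sum_{i\geq0}(-1)^i(a-1)\cdots(a-i)z^{-1-i}\pmod{B^+}.$$ On
  $\partial U_\psi$ we have $|z^{-1}|=p^{1/(p-1)}R_0^{-q}$, so by
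  Lemma \ref{series}(a) the right side is a locally analytic
  $S^\partial$-valued function of $a$.  Up to a constant sign,
  $P_\psi(a,b)$ is its product with
  $$\left(p^{(n+e-1)/e-\eta_0}z/t_1\right)^a
  \left(p^{\eta_0}/t_2\right)^b.$$ By (\ref{wz}) and Lemma
  \ref{periods}(a), the $M_0$th power of each expression in
  parentheses is $\sim1$.
\end{proof}

\begin{prop}\label{tame}
  Suppose that $\psi$ is tame, and let $Z_\delta$ be the set of
  $(a,b)$ for which $\alpha$ and $\alpha+a$ are $\delta$-Diophantine.
  Then $P_\psi$ lies in $(S^\partial/S)\ho\scr{C}(Z_\delta)$.
\end{prop}
\begin{proof}
  Define powers of $u=1-y$ in $B^+$ by the binomial series.  The
  $(q-1)$th power of $T_1u^{-1/(q-1)}$ is $-p$, so this element is
  $\pi_1$, and we may take $c_\psi=T_1^\nu u^{-\nu/(q-1)}$.  By Lemma
  \ref{periods}(b) we can write $t_1=pyT_1v_1$ and $t_2=T_1^pv_2$ with
  $v_i^{M_0}\sim1$.  Using $T_1^{q-1}=-pu$ and $\eta_0=p/(q-1)$, we
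  get
  $$p^{\eta_0(b-a)+pa/(p-1)}c_\psi t_1^{-a}t_2^{-b}
  =v_0v_1^{-a}v_2^{-b}\cdot y^{-a}u^{-\alpha},$$ where $v_0\in
  S^\times$ is independent of $(a,b)$.  Therefore $P_\psi(a,b)$ is the
  class of $v_0v_1^{-a}v_2^{-b}F$, where
  $$F=\frac{(a-1)!}{(\alpha)_a}\,y^{-a}\sum_{i=0}^{a-1}
  \frac{(\alpha)_i}{i!}y^i.$$ It remains to interpolate this rational
  function on the two boundary circles.

  A telescoping sum gives
  $\frac{d}{dy}(u^\alpha y^aF)=-u^{\alpha-1}y^{a-1}$, which says that
  $$yu\frac{dF}{dy}+(au-\alpha y)F=-1.$$ For any Laurent expansion
  $F=\sum F_iu^i$, this means that
  $(\alpha+i)F_i-(\alpha+a+i-1)F_{i-1}$ is $1$ for $i=0$ and is $0$
  otherwise.  Since $F$ has its only pole at $u=1$ and vanishes at
  $u=\infty$, we conclude that
  $$F=\sum_{i\geq0}\frac{(\alpha+a)_i}{(\alpha)_{i+1}}u^i\quad(|u|<1),
  \qquad F=\sum_{i\geq0}\frac{(1-\alpha)_i}{(1-\alpha-a)_{i+1}}
  u^{-1-i}\quad(|u|>1).$$ Lemma \ref{series}(b) applies to the first
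  series on $|u|=r_0$ and to the second on $|u|=r_0^{-1}$.
\end{proof}

\section{A family of local representations}\label{sec:local}

Let $f$ be as in Theorem \ref{maintheorem}, and put $V=\rho_f|_G$ and
$h=k_0-1$.  By local-global compatibility \cite{saito}, $V$ is
potentially crystalline with filtration jumps $0$ and $h$, and its
Weil--Deligne representation is irreducible.  As $p$ is odd, the
latter is induced from a quadratic field $L$.  The inertia group of
$L$ acts on $D=D_\pst(V)$ through two characters $\chi_1$ and $\chi_2$
of $\OO_L^\times$, which are conjugate under $\tau$.  If $L$ is
ramified and $\chi_2/\chi_1$ is not wild, then the representation is
also induced from the unramified quadratic field, and we use that
field instead.  Thus $\psi=\chi_2/\chi_1$ is a character of the kind
considered in Section \ref{sec:polar}.  It is tame exactly when $f$
has depth zero.  In this section $R$, $S$ and $S^\partial$ are formed
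from $U_\psi$.

Let $D=D_1\oplus D_2$ be the decomposition into inertial eigenspaces.
The summands are stable under $\varphi$ and $G_L$, and are exchanged
by $\tau$.  Hence
$$V\otimes_{\Q_p}B_e=\scr{V}_1\oplus\scr{V}_2=\Ind\scr{V}_2,\qquad
\scr{V}_i=(D_i\otimes B_\cris)^{\varphi=1}.$$ By Hilbert's Theorem 90,
$D_i$ has a basis $\be_i$ on which $G_L$ acts through $\chi_i$.
Crystalline periods lie in $\OO(Y)[1/t]$, so $(\be_1,\be_2)$ is a
basis of $V\otimes_ES[1/Q]$.  Put $c_i=c_{\chi_i^{-1}}$, and normalize
so that $c_\psi=c_1/c_2$.  Then $(c_1\be_1,c_2\be_2)$ is a basis of
$D_\dR(V)=(V\otimes_EB)^{G_L}$.

Choose the numbering so that $c_1\be_1\notin\Fil^h$.  Then $\Fil^h$ is
spanned by $c_2\be_2-\lambda_0\Gamma_\psi(h,0)c_1\be_1$ for some
$\lambda_0\in E$, and the lattice $V\otimes
B^+=\Fil^0(D_\dR(V)\otimes B)$ is spanned by
\begin{equation}\label{basis}
\be_1\quad\text{and}\quad t_1^{-h}\be_2-\lambda_0P_\psi(h,0)\be_1.
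\end{equation}
If we lift $P_\psi(h,0)$ to $S[1/Q]$, these vectors form a basis of
both $V\otimes B^+$ and $V\otimes S[1/Q]$, and hence of $V\otimes S$.
When $\lambda_0=0$, the projection onto $\scr{V}_1$ preserves
$V\otimes B_\dR^+$, so $V|_{G_L}$ is reducible and $V$ is induced.
Thus both numberings are allowed if $V$ is not induced.

We now deform (\ref{basis}) by replacing $(h,0)$ with $(h+m,-m)$.
Write $m=Mx$, where to begin with $M=2M_0$.  If $\psi$ is wild, let
$Z=\Z_{\geq0}$ and $A=\LA_n$ with $n$ large.  If $\psi$ is tame, let
$Z$ be the set of integers $x\geq0$ with $(h+m,-m)\in Z_{\delta_0}$,
and let $A=\scr{C}(Z)$.  By Lemma \ref{dioph}, we may choose
$\delta_0$ so that $Z$ contains $0$ and all powers of $p$.  In either
case Section \ref{sec:polar} shows that
$$P=P_\psi(h+m,-m)\in(S^\partial/S)\ho A.$$ Shrinking $A$ multiplies
$M$ by a power of $p$ and preserves these properties.  The characters
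$\beta_i^{m}$ and $\varepsilon^{m/2}$ are continuous with values in
$A^\times$, and $(\beta_1^\tau)^m=\beta_2^m$.  We also let
$\lambda=\lambda_0+p^rx'$ vary, and put $A'=A\ip{x'}$.

\begin{prop}\label{localfamily}
  After shrinking $A$ and increasing $r$, there is a continuous
  representation of $G$ on a free $A'$-module $\mathbf{V}$ of rank two
  with the following properties.
  \begin{enumerate}
  \item[(a)] The fiber at $x=x'=0$ is $V$, and $\det\mathbf{V}=
    \varepsilon^{-m}\det V$.
  \item[(b)] The module $\mathbf{V}\ho S$ contains a vector $\be_1$ on
    which $G_L$ acts through $\chi_1\beta_2^{-m}$.
  \item[(c)] The fiber at a point of $Z\times\OO_E$ is potentially
    crystalline with jumps $0$ and $h+m$.  Its Weil--Deligne
    representation is irreducible and has the same inertial type as
    that of $V$.  The vector $\bd_1=c_1t_2^m\be_1$ lies in its
    $D_\dR$, but not in $\Fil^1$.
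  \item[(d)] The derivative of $\mathbf{V}$ with respect to $x'$ at
    the origin is a nonzero class in $H^1_g(G,\ad V)$.
  \end{enumerate}
\end{prop}
\begin{proof}
  A subscript $A'$ denotes completed tensor product with $A'$.  Over
  $U^c$ we take the semilinear $G$-module
  $$\scr{M}=\Ind(\scr{V}_2\otimes R_{A'}\otimes\beta_1^{-m}).$$ Using
  $\tau$, we identify its underlying module with $V\otimes R_{A'}$.
  Then $G_L$ acts on the vectors $\be_1$ and $\be_2$ of
  $\scr{M}\otimes S^\partial_{A'}$ through $\chi_1\beta_2^{-m}$ and
  $\chi_2\beta_1^{-m}$.  Lift $P$ to $\widetilde P\in S^\partial\ho
  A$.  Over $U_\psi$ we take the free $S_{A'}$-submodule $\scr{N}$ of
  $\scr{M}\otimes S^\partial_{A'}$ with basis
  $$\be_1\quad\text{and}\quad\bb=t_1^{-h}\be_2-\lambda\widetilde
  P\be_1.$$ The group $G_L$ acts on $P$ through
  $\psi\beta_1^{-h-m}\beta_2^m$, since it does so at each point of
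  $Z$.  Therefore
  $$\sigma\bb\equiv(\chi_2\beta_1^{-h-m})(\sigma)\,\bb
  \pmod{S_{A'}\be_1}\qquad(\sigma\in G_L),$$ and $\scr{N}$ is
  $G_L$-stable.

  The modules $\scr{M}$ and $\Ind\scr{N}=\scr{N}\oplus\tau\scr{N}$
  span the same module over $\Ind S^\partial_{A'}$.  By (\ref{basis}),
  their fibers at the origin are $V\otimes R$ and $V\otimes\Ind S$.
  So they have bases whose transition matrix $\Xi$ equals $1$ at the
  origin.  By (\ref{shrink}) we may assume that $\Xi$ is as close to
  $1$ as we like.  The surjection in (\ref{mv}) has a bounded section,
  so successive approximation (Cartan's lemma) gives
  $\Xi=\Xi_1\Xi_2$, with $\Xi_1$ invertible over $R_{A'}$ and $\Xi_2$
  invertible over $\Ind S_{A'}$.  Thus $\scr{M}$ and $\Ind\scr{N}$
  have a common basis.  By (\ref{mv}), the $A'$-span of this basis is
  $$\mathbf{V}=\scr{M}\cap\Ind\scr{N},$$ which is therefore a
  continuous representation of $G$ with $\mathbf{V}\ho R=\scr{M}$ and
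  $\mathbf{V}\ho S=\scr{N}$.  This gives (b) and the first part of
  (a).

  The vector $\be_1\wedge\bb=t_1^{-h}\be_1\wedge\be_2$ does not depend
  on the parameters.  So $\det\mathbf{V}$ is the twist of $\det V$ by
  the character through which the action on $\det\scr{M}$ has been
  modified.  That character equals $\varepsilon^{-m}$ on $G_L$ and is
  trivial at the origin, so it equals $\varepsilon^{-m}$ after
  shrinking.  This proves (a).

  At a point of $Z\times\OO_E$ we may replace $\widetilde P$ by a lift
  in $S[1/Q]$.  The bundle on $X$ glued from $\scr{M}$ and
  $\Ind\scr{N}$ then agrees with $\Ind(\scr{V}_2\otimes\beta_1^{-m})$
  away from $\infty$ and $\tau\infty$, and the identification is
  meromorphic at these two points.  Taking meromorphic sections, we
  find that the fiber $V'$ of $\mathbf{V}$ satisfies $V'\otimes
  B_e=\Ind(\scr{V}_2\otimes\beta_1^{-m})$.  Since $\beta_1^{-m}$ is
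  crystalline, $V'$ is potentially crystalline, with
  $$D_\pst(V')=\Ind\left(D_2\otimes D_\cris(\beta_1^{-m})\right).$$
  The vectors $\bd_1=c_1t_2^m\be_1$ and $\bd_2=c_2t_1^m\be_2$ form a
  basis of $D_\dR(V')$.  By the definition of $P$, the lattice
  $V'\otimes B^+$ is spanned by
  $$\bd_1\quad\text{and}\quad t_1^{-h-m}
  \left(\bd_2-\lambda\Gamma_\psi(h+m,-m)\bd_1\right).$$ This proves
  (c).

  The same computation applies at $x=0$ with coefficients in
  $E[x']/(x'^2)$.  It shows that the first-order deformation in (d) is
  potentially crystalline, with constant $(\varphi,G)$-module and
  non-constant filtration.  A trivialization would give an
  endomorphism of the $(\varphi,G)$-module $D$ that does not preserve
  $\Fil^h$.  But all such endomorphisms are scalar, because the
  Weil--Deligne representation is absolutely irreducible.
\end{proof}

\section{A family of newforms}\label{sec:global}

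We need two global theorems.  The first, due to Newton--Thorne
\cite[Theorem~B]{nt}, is that $H^1_f(\Q,\ad\rho_f)=0$ for every
newform $f$ of weight at least two without complex multiplication.
The second is the Fontaine--Mazur conjecture for $p\geq5$: a
continuous, odd, irreducible two-dimensional $p$-adic representation
of $G_\Q$ that is unramified almost everywhere, and is potentially
semistable at $p$ with distinct Hodge--Tate weights, is a Tate twist
of the representation of a newform.  This is due to Kisin, Emerton,
Hu--Tan, Skinner--Wiles and Pan; see \cite[Theorem~1.0.4]{pan}.

\begin{prop}\label{globalfamily}
  After shrinking $A$, there is a deformation $\rho_A$ of
  $\overline{\rho}_f$ over $A$, unramified outside $N$, such that
  $\rho_A|_G$ is the specialization of $\mathbf{V}$ at some value
  $x'\in A$.  Its fiber at $x\in Z$ is $\rho_{f_k}$ for a newform
  $f_k$ of weight $k=k_0+Mx$ and level $N$ that is supercuspidal at
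  $p$, and $f_{k_0}=f$.
\end{prop}
\begin{proof}
  Let $\mathfrak{X}$ and $\mathfrak{X}_p$ be the rigid generic fibers
  of the deformation rings, with determinant $\det\rho_f$, of
  $\overline{\rho}_f$ (unramified outside $N$) and of
  $\overline{\rho}_f|_G$.  They exist by (H).  As $V$ is absolutely
  irreducible, $H^0$ and $H^2$ of $\ad V$ vanish.  So $\mathfrak{X}_p$
  is smooth of dimension three at $V$, and $H^1_g(G,\ad V)=H^1_f(G,\ad
  V)$ is a line in its tangent space.  For $\ell\neq p$, the local
  component of $f$ is generic, so $H^1(\Q_\ell,\ad\rho_f)=
  H^1_f(\Q_\ell,\ad\rho_f)$.  The theorem of Newton--Thorne therefore
  says that
  $$H^1(\Z[1/N],\ad\rho_f)\longrightarrow H^1(G,\ad V)/H^1_g(G,\ad
  V)$$ is injective.  The target has dimension two, while the global
  Euler characteristic formula gives $h^1=2+h^2$ for the source.  So
  the map is bijective and $h^2=0$.  Hence, near $\rho_f$, the space
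  $\mathfrak{X}$ is a smooth surface in $\mathfrak{X}_p$ transverse to
  $H^1_g$.  Let $F=0$ be a local equation for it.

  By (\ref{shrink}), we may assume that the matrices of
  $\mathbf{V}\otimes\varepsilon^{m/2}$ are uniformly as close to those
  of $V$ as we like.  Their entries then generate a profinite local
  subring of $A'$, and the resulting map from the local deformation
  ring extends to any given small affinoid neighborhood of $V$.  So
  $F$ pulls back to an element $F(x,x')$ of $A\ip{x'}$.  By
  Proposition \ref{localfamily}(d), $F(0,x')$ has a simple zero at
  $x'=0$.  We first rescale $x'$, then rescale $F$, and then shrink
  $A$, to arrange that $\|F-x'\|<1$.  Hensel's lemma now gives a
  solution $x'\in A$ of $F=0$ that vanishes at $x=0$.  This is an
  $A$-valued point of a small neighborhood of $\rho_f$ in
  $\mathfrak{X}$.  Let $\rho_A$ be its twist by $\varepsilon^{-m/2}$.

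  By Proposition \ref{localfamily}(c) and the Fontaine--Mazur
  conjecture, the fiber at $x\in Z$ comes from a newform $f_k$ of
  weight $k_0+m$ that is supercuspidal at $p$, with the same conductor
  at $p$ as $f$.  For $\ell\neq p$, consider the Weil--Deligne
  representation at $\ell$ over a small polydisc around $\rho_f$ in
  $\mathfrak{X}$.  Its restriction to inertia is constant.  If the
  monodromy operator is nonzero at $\rho_f$, it is nonzero nearby.  If
  it is zero at $\rho_f$, then by genericity the Weil representation
  admits no nonzero map to its cyclotomic twist there.  This is an
  open condition, so the monodromy vanishes nearby.  Thus the
  conductor at $\ell$ is constant once $A$ has been shrunk.
\end{proof}

Put $\scr{K}=k_0+MZ$.  The traces of $\rho_A$ lie in $A$, so part (a)
of Theorem \ref{maintheorem} follows.  Here, and below, a function of
$x=(k-k_0)/M\in\Z_p$ is extended by zero to all $k\in\Z_p$.

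\section{Some results of Kato and Nakamura}\label{sec:kato}

Let $g$ be a newform of weight $k\geq2$ and level $N$, with $p\mid N$.
Kato attaches to $\gamma\in\rho_g^*$, linearly in $\gamma$, a class in
the cyclotomic Iwasawa cohomology of $\rho_g^*(1)$.  Let $\bz_\gamma$
be this class with its Euler factors at the primes $\ell\mid N$,
$\ell\neq p$, removed.  Regard a Dirichlet character $\theta$ as the
Galois character taking geometric Frobenius at $\ell$ to
$\theta(\ell)$.  For $j\in\Z$, we obtain by specialization a class
$$\bz_\gamma(\theta,j)\in
H^1(\Q,(\rho_g\otimes\theta\varepsilon^j)^*(1)).$$ If the
prime-to-$p$ part $\theta'$ of $\theta$ is nontrivial, we apply this
construction to $g\otimes\theta'$.  In doing so we identify the Betti,
de Rham and \'etale realizations of $g\otimes\theta'$ with the tensor
products of those of $g$ and $\theta'$.  Tate twists in $D_\dR$ are
trivialized using $t$.

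\begin{theo}[Kato, {\cite[Theorems 12.4 and 12.5]{kato}}]\label{kato}
  Suppose that $\gamma$ has nonzero components in both eigenspaces of
  complex conjugation.
  \begin{enumerate}
  \item[(a)] Let $\omega$ be a basis of $\Fil^0D_\dR(\rho_g^*)$.
    There are periods $\Omega^\pm\in\C^\times$, depending on $\gamma$
    and $\omega$, such that for all $\theta$ and $1\leq j\leq k-1$,
    $$\exp^*\bz_\gamma(\theta,j)=\frac{L^{(N)}(g,\theta,j)}{(2\pi
      i)^j\Omega^\pm}\;\omega\otimes\omega_\theta,\qquad
    \pm=(-1)^j\theta(-1).$$ Here $\omega_\theta$ is a basis of
    $D_\dR(\theta^{-1})$ that depends only on $\theta$.
  \item[(b)] Suppose that $g$ has no complex multiplication, and that
    $W=\rho_g\otimes\theta\varepsilon^j$ has no nonzero invariants
    under any decomposition group.  Localize the Iwasawa cohomology of
    $W^*(1)$ at the trivial character.  Then $H^1_{\mathrm{Iw}}$ is
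    free of rank one, $\bz_\gamma$ is nonzero in it, and
    $\mathrm{length}\,H^2_{\mathrm{Iw}}\leq
    \mathrm{length}\,(H^1_{\mathrm{Iw}}/\bz_\gamma)$.
  \end{enumerate}
\end{theo}

\begin{theo}[Nakamura, {\cite[Theorem 1.1]{nakamura}}]\label{nakamura}
  Let $\overline{\rho}$ be odd and satisfy (H), and let $\rho^u$ be
  its universal deformation unramified outside a finite set
  $\Sigma\ni p$.  There is a map
  $$(\rho^u)^*\longrightarrow
  H^1_{\mathrm{Iw}}(\Z[1/\Sigma],(\rho^u)^*(1)),$$ linear over the
  deformation ring, whose specialization at any point attached to a
  newform is Kato's map with the Euler factors at
  $\Sigma\smallsetminus\{p\}$ removed.
\end{theo}

Hypothesis (H) is invariant under twisting, so Theorem \ref{nakamura}
applies to $\rho_A\otimes\theta'$ for every $\theta'$.

\section{Interpolation of critical values}\label{sec:interp}

Since $p$ is odd, both eigenspaces of complex conjugation in
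$\rho_A^*$ are free of rank one.  Let $\gamma$ be the sum of a
generator of each.  For $k\in\scr{K}$, the line
$\Fil^0D_\dR(\rho_{f_k}^*)$ is the annihilator of
$\Fil^1D_\dR(\rho_{f_k})$.  By Proposition \ref{localfamily}(c), it
has a unique basis $\omega_k$ with
$$\ip{\bd_1,\omega_k}=p^{\eta_0(k-k_0)}.$$ Let $\Omega_k^\pm$ be the
periods that Theorem \ref{kato} attaches to $\gamma$ and $\omega_k$.

Fix $\theta$, $j_0$ and $\delta$.  Let $\psi_\theta$ be the character
of $\OO_L^\times$ that agrees with $(\chi_1\theta)^{-1}$ on inertia.
Since $\psi$ is the quotient of $\psi_\theta$ by its conjugate, the
conductor of $\psi_\theta$ is at least that of $\psi$.  So
$\psi_\theta$ is a character of the kind considered in Section
\ref{sec:polar}, and $U_{\psi_\theta}\subseteq U_\psi$.  From now on
$R$, $S$ and $S^\partial$ are formed from $U_{\psi_\theta}$, and we
restrict $\be_1$ to this set.

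If $\psi_\theta$ has conductor $\pi^n$, the formula for the conductor
of an induced representation gives $n_\theta=2(n+e-1)/e$.  In
particular, $n_\theta=2$ exactly when $\psi_\theta$ is tame.  In that
case we define $\nu_\theta$ by writing $\psi_\theta$ as the
$\nu_\theta$th power of the Teichm\"uller character.  We choose
$\alpha_0$ so that the number $\alpha$ of Section \ref{sec:polar},
evaluated at $(a,b)=(j,j-m)$ with $m=k-k_0$, is given by
(\ref{alpha}).  In both cases we then have
\begin{equation}\label{gammae}
\Gamma_{\psi_\theta}(j,j-m)=p^{-\eta_0m}\,\scr{E}_\theta(k,j)\,(j-1)!.
\end{equation}

Let $Z_\theta$ be the set of pairs $(x,j)$ with $x\in Z$, $j\geq1$ and
$j\equiv j_0$ modulo $M_0$, for which $(k,j)$ is $\delta$-regular.
Note that we impose no upper bound on $j$.  Put
$A_\theta=\scr{C}(Z_\theta)$ if $f$ has depth zero.  Otherwise let
$A_\theta$ be the algebra $\LA_{n'}$ on $\Z_p^2$, with $n'$ large.
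Then
$$\mathbf{W}=(\rho_A\otimes_AA_\theta)\otimes\theta\varepsilon^j$$ is
a continuous representation of $G_\Q$ over $A_\theta$.

\begin{prop}\label{classes}
  There are a class $\kappa\in H^1(G,\mathbf{W})$ and a basis
  $\bd_\theta$ of $D_\dR(\theta)$ such that, at every point of
  $Z_\theta$,
  $$\kappa(k,j)=\Gamma_{\psi_\theta}(j,j-m)\,
  \exp(t^{-j}\bd_1\otimes\bd_\theta),$$ where $\exp$ is the
  Bloch--Kato exponential.  The basis $\bd_\theta$ does not depend on
  $j_0$ or $\delta$.
\end{prop}
\begin{proof}
  The character $\psi_\theta\chi_1\theta$ of $G_L$ is unramified of
  finite order.  So there is a unit $v_\theta$ of
  $L^{\mathrm{nr}}\otimes_LE\subseteq S$ on which $G_L$ acts through
  its inverse.  By Proposition \ref{localfamily}(b), $G_L$ acts on
  $v_\theta\be_1\in\mathbf{W}\ho S$ through
  $\psi_\theta^{-1}\beta_2^{-m}\varepsilon^j$.  By Propositions
  \ref{wild} and \ref{tame}, $P_{\psi_\theta}(j,j-m)$ lies in
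  $(S^\partial/S)\ho A_\theta$, and $G_L$ acts on it through
  $\psi_\theta\beta_2^m\varepsilon^{-j}$.  Hence
  $$P_{\psi_\theta}(j,j-m)\,v_\theta\be_1\in
  H^0(G_L,\mathbf{W}\ho(S^\partial/S))
  =H^0(G,\mathbf{W}\ho\Ind(S^\partial/S)).$$ Let $\kappa$ be the image
  of this element under the connecting map of (\ref{fund}) tensored
  with $\mathbf{W}$.

  At a point of $Z_\theta$ the element has coefficients in $B/B^+$,
  and it is the class of
  $\Gamma_{\psi_\theta}(j,j-m)t^{-j}\bd_1\otimes\bd_\theta$, where
  $\bd_\theta=c_{\psi_\theta}v_\theta/c_1$.  The sequence (\ref{fund})
  contains the fundamental exact sequence, whose connecting map is by
  definition the Bloch--Kato exponential \cite[\S3]{bk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
  Only (b) and (c) remain.  Pushing forward the class of Theorem
  \ref{nakamura}, we get $\bz\in H^1(\Q,\mathbf{W}^*(1))$ whose value
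  at each point of $Z_\theta$ is the class $\bz_\gamma(\theta,j)$ of
  $f_k$.  The complex of continuous cochains of $G$ in $E(1)$ is a
  complex of Banach spaces with finite-dimensional cohomology.  It
  follows that $H^2(G,A_\theta(1))=A_\theta$, compatibly with
  specialization.  The cup product at $p$ thus gives an element
  $$\scr{F}=\ip{\kappa,\bz}\in A_\theta.$$ The maps $\exp$ and
  $\exp^*$ are adjoint under Tate duality.  So for $1\leq j\leq k-1$,
  Proposition \ref{classes}, Theorem \ref{kato}(a) and (\ref{gammae})
  give
  \begin{eqnarray*}
  \scr{F}(k,j)&=&\Gamma_{\psi_\theta}(j,j-m)\,\ip{\bd_1,\omega_k}\,
  \ip{\bd_\theta,\omega_\theta}\,\frac{L^{(N)}(f_k,\theta,j)}{(2\pi
    i)^j\Omega_k^\pm}\\ &=&\ip{\bd_\theta,\omega_\theta}\,
  \scr{L}(k,\theta,j).
  \end{eqnarray*}
  The constant $\ip{\bd_\theta,\omega_\theta}$ is nonzero, and we
  scale $\kappa$ so that it is $1$.  Then $\scr{F}$ is the required
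  function.  If $f$ does not have depth zero, we have been in the
  analytic case throughout, which gives (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{onevariable}]
  Suppose that $(k_0,s)$ is $\delta$-regular.  We have $1\leq j_n\leq
  k_n-1$, and by Lemma \ref{dioph} the pairs $(k_n,j_n)$ are
  $\delta'$-regular for some $\delta'\leq\delta$ that is independent
  of $n$ and $s$.  Form $\scr{F}$ using $\delta'$, and extend it to a
  smooth function on $\Z_p^2$.  Then the limit exists and equals
  $\scr{F}(k_0,s)$.  If $s=j$ is a positive integer, then $(0,j)$
  itself lies in $Z_\theta$, so
  \begin{equation}\label{values}
    L_p(f,\theta,j)=\ip{\kappa(k_0,j),\bz_\gamma(\theta,j)}.
  \end{equation}
  For any integer $s_0$, the points $s_0+M_0p^n$ are all
  $\delta$-regular for one $\delta$, again by Lemma \ref{dioph}.  The
  values at these points determine the Taylor series at $s_0$, which
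  is therefore independent of all choices of extension.  This proves
  (a).

  For (b), put $s_0=k_0/2$ and
  $W=\rho_f\otimes\theta\varepsilon^{s_0}$.  By purity, the local
  cohomology of $W$ at every $\ell\neq p$ vanishes, and $W$ is
  irreducible at $p$.  So Theorem \ref{kato}(b) applies.  Let $a$ be
  the length of $H^1_{\mathrm{Iw}}/\bz_\gamma$.  We can then write
  $g_1\bz_\gamma=g_2\bz'$, where $\bz'$ is a global Iwasawa class and
  $g_1,g_2$ are Iwasawa functions vanishing at $s_0$ to orders $0$ and
  $a$.  By (\ref{values}), on regular positive integers $j$ we have
  $$g_1(j)L_p(f,\theta,j)=g_2(j)\ip{\kappa(k_0,j),\bz'(j)},$$ and the
  last pairing is again the restriction of a smooth function.  In
  particular $L_p(f,\theta,s)$ vanishes to order at least $a$ at
  $s_0$.

  By Poitou--Tate duality, the kernel of $H^1_f(\Q,W)\to H^1_f(G,W)$
  is dual to a subspace of the global $H^2$ of $W^*(1)$.  So this
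  kernel has dimension at most $a$.  If the map is zero, we are done.
  Otherwise it is onto the line $H^1_f(G,W)$, which contains
  $\kappa(k_0,s_0)$.  Global reciprocity then gives
  $\ip{\kappa(k_0,s_0),\bz'(s_0)}=0$, so the order of vanishing is at
  least $a+1$.  This proves (b).

  For (c), recall from Section \ref{sec:local} that both numberings of
  $\chi_1$ and $\chi_2$ are allowed.  Let $j\geq k_0$.  The
  representation $V\otimes\theta\varepsilon^j$ has $D_\cris=0$ and
  $\Fil^0D_\dR=0$, so $\exp$ is an isomorphism from its $D_\dR$ onto
  its two-dimensional $H^1$.  By Proposition \ref{classes}, the two
  classes $\kappa(k_0,j)$ therefore form a basis of this $H^1$.  By
  (\ref{values}), both $p$-adic $L$-functions can vanish at $j$ only
  if $\bz_\gamma(\theta,j)$ is trivial at $p$.  By Theorem
  \ref{kato}(a) and the non-vanishing theorems of Rohrlich and
  Jacquet--Shalika (see \cite[Theorem~13.5]{kato}), the localization
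  of $\bz_\gamma$ at $p$ is non-torsion on every component of the
  Iwasawa algebra.  Hence it vanishes at only finitely many
  characters.
\end{proof}

\begin{proof}[Proof of Corollary \ref{squareroots}]
  The characters $\chi_D$ and $\chi_{D'}$ agree at infinity and at
  each prime dividing $N$.  So they give the same factor
  $\scr{E}_\theta$, the same regular pairs, the same period and the
  same omitted Euler factors, and these Euler factors are nonzero at
  the center.  The ratio in the statement is therefore
  $\scr{L}(k,\chi_D,k/2)/\scr{L}(k,\chi_{D'},k/2)$.  Since $2M_0$
  divides $M$, the class of $k/2$ modulo $M_0$ is constant.  So the
  numerator and the denominator are restrictions of elements of
  $\scr{C}(\Z_p)$ in the variable $x$.  For small $\delta$ the pair
  $(k_0,k_0/2)$ is regular, and both elements are nonzero at $x=0$.
  By (\ref{shrink}), after shrinking they are as close to their values
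  at $0$ as we like, and the binomial series gives a square root of
  their quotient.
\end{proof}

\end{document}
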